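\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\enspace\ignorespaces}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\sgn}{\{-1,1\}}
\newcommand{\Search}{\operatorname{Search}}
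\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Exact Quantum Algorithms for Total Search Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Exact quantum algorithms give at most a cubic query speedup for total Boolean
functions. We show that they give an exponential speedup for total search
problems with efficiently verifiable solutions. Earlier superpolynomial query
speedups for verifiable problems needed a promise on the input or a nonzero
probability of failure.

For every $\eps>0$ we construct a search problem on $N$ bits whose solutions
can be checked with $O_\eps(\log N)$ queries. A quantum algorithm solves it
with certainty, on every input, using $O_\eps(\log N)$ parallel queries. A
randomized algorithm needs $N^{1-\eps}$ queries, even on uniformly random
inputs. The logarithm is necessary for hardness on this distribution. With
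polylogarithmically many quantum queries, the classical bound becomes
$\Omega(N)$.

An explicit version runs in polynomial time with Hadamard, Toffoli and NOT
gates. It gives a form of the Yamakawa--Zhandry random-oracle separation in
which the quantum algorithm succeeds with probability one for every oracle.
We also obtain total, verifiable communication problems that have exact quantum
simultaneous-message protocols of polylogarithmic cost and require
$N/\polylog N$ bits of interactive randomized communication.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A quantum algorithm is \emph{exact} if it stays within its query budget and
returns a correct answer with probability one. For a total Boolean function
such an algorithm can be simulated classically. The deterministic, randomized
and exact quantum query complexities satisfy
\begin{equation}\label{eq:cubic}
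 R(f)\le D(f)=O\bigl(Q_E(f)^3\bigr)
\end{equation}
by a theorem of Midrijanis~\cite{Mid}.

Two ways around this bound are known. One is to make a promise about the input.
Exact algorithms can then be exponentially faster than randomized ones, as in
Simon's problem~\cite{BH}. The other is to allow many correct answers and a
small probability of failure. Yamakawa and Zhandry~\cite{YZ} found a search
problem in which every input has a solution, solutions are easy to check, and a
quantum algorithm finds one superpolynomially faster than any classical
algorithm. Their algorithm runs a decoder that occasionally fails, so it is not
exact.

These results leave open whether one can give up both the promise and the
failure probability. Let $V(\cS)$ be the number of classical queries needed to
check a proposed solution of a search problem $\cS$. Does every total search
problem satisfy
\begin{equation}\label{eq:question}
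 R(\cS)\le\bigl(Q_E(\cS)+V(\cS)\bigr)^{O(1)}\,?
\end{equation}
The term $V(\cS)$ is what makes this a real question. Without it, a promise
problem becomes total when all answers are accepted outside the promise. Total
problems on $N$ bits with $V(\cS)=\polylog N$ form the decision-tree version of
the class $\mathsf{TFNP}$.

We show that \eqref{eq:question} fails, and by nearly the largest possible
margin. In our problems the validity of a solution is expressed by a Boolean
predicate whose polynomial degree is much smaller than the number of bits needed
to force its value. The quantum algorithm has to handle only as many bits as the
degree, and it handles them without error. A classical algorithm has to control
many more.

\subsection{Our results}

All classical lower bounds below hold for a uniformly random input, and hence
also in the worst case. The input length $N$ is even and sufficiently large.

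\begin{theorem}[Logarithmic versus nearly linear, Corollary~\ref{cor:query}]
\label{thm:intro-log}
For every $\eps>0$ there is a total search problem $\cS$ on $N$ bits with
\[
 Q_E(\cS)=O_\eps(\log N),\qquad V(\cS)=O_\eps(\log N),
\]
such that every randomized algorithm making at most $N^{1-\eps}$ queries
succeeds with probability at most $1/N$. The quantum algorithm makes all its
queries in parallel.
\end{theorem}

The quantum bound is optimal up to a constant. By
Proposition~\ref{prop:log-needed}, a problem with $V(\cS)=\polylog N$ that needs
$N^{\Omega(1)}$ classical queries on uniform inputs has
$Q_E(\cS)=\Omega(\log N)$. A few more quantum queries make the classical bound
optimal instead.

\begin{theorem}[Polylogarithmic versus linear, Corollary~\ref{cor:query}]
\label{thm:intro-linear}
There is a total search problem $\cS$ on $N$ bits with
\[
 Q_E(\cS)=O(\log^{2.71}N),\qquad V(\cS)=O(\log^{3.71}N),
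\]
such that every randomized algorithm making at most $N/56$ queries succeeds with
probability at most $1/N$.
\end{theorem}

These two problems come from a probabilistic construction, and only queries are
counted. At the price of a smaller exponent, everything can be made explicit and
efficient.

\begin{theorem}[A polynomial-time algorithm, Theorem~\ref{thm:explicit}]
\label{thm:intro-explicit}
For every $0<\alpha<\frac12\log_2\frac32=0.2924\ldots$ there is a family of total
search problems, on $N$ bits for infinitely many $N$, with the following
properties. Solutions can be checked in time $\polylog N$. A uniform circuit of
$\polylog N$ Hadamard, Toffoli, NOT and query gates finds a solution with
probability one on every input. Every randomized algorithm making at most
$N^\alpha$ queries succeeds with probability at most $1/N$.
\end{theorem}

It follows that, relative to a random oracle, some total $\mathsf{NP}$ search
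problem is solvable in exact quantum polynomial time but not in probabilistic
polynomial time (Corollary~\ref{cor:oracle}). The quantum algorithm is correct
for every oracle.

\begin{theorem}[Communication separations, Corollary~\ref{cor:comm}]
\label{thm:intro-comm}
There are total two-party search problems on $N$ input bits, in which each player
can check a solution locally, with the following costs:
\begin{center}
\begin{tabular}{ll}
exact quantum simultaneous messages & randomized two-way communication\\\hline
$O_\eps(\log^2N)$ & $\ge N^{1-\eps}$, for any fixed $\eps>0$\\
$O(\log^{3.71}N)$ & $\Omega(N/\log^{3.71}N)$
\end{tabular}
\end{center}
The quantum protocols use no shared randomness or entanglement. The classical
protocols may use public coins.
\end{theorem}

For verifiable problems, G\"o\"os, Gur, Jain and Li~\cite{GGJL} separated these
two models with a bounded-error quantum protocol and a classical lower bound of
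$2^{(\log N)^{\Omega(1)}}$. Theorem~\ref{thm:intro-comm} removes the error and
raises the lower bound to nearly linear.

\subsection{Proof strategy}

A candidate solution $c$ lists $n$ addresses $a_1,\ldots,a_n$ and $n$ signs
$\sigma_1,\ldots,\sigma_n$. It is valid for $x\in\sgn^N$ if
\[
 P(\sigma_1x_{a_1},\ldots,\sigma_nx_{a_n})=1,
\]
where $P$ is a fixed predicate of degree $d$. Suppose that, for a random
candidate, any $2d$ of the signs are uniform given their addresses. Then the
monomials of $P$, viewed as functions of the candidate, are orthogonal. A
superposition over monomials can be prepared with $d$ queries, and a fixed
isometry carries it to a superposition over the valid candidates. Nothing is
truncated, so the algorithm is exact. The same identity proves totality.

This much independence has a classical price. One expects a classical algorithm
to be able to control about $2d$ coordinates of a candidate. We therefore need a
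predicate that remains unlikely after many more than $d$ of its inputs have been
fixed. We take a conjunction of copies of Ambainis's iterated sortedness
function. At depth $j$ this function has degree $2^j$, and fixing $k$ inputs
gives it bias at most $k/3^j$. The ratio $(3/2)^j$ is the source of the
separation.

It remains to find a set of candidates that has the required independence
exactly, and in which a set of classical queries comes close to forcing only a
few candidates. A random set has the second property, and a small reweighting
gives it the first. Folded Reed--Solomon codes have both, with weaker
parameters, and their decoder implements the isometry in polynomial time.

\subsection{Relation to previous work}

For total Boolean functions, the first superlinear exact speedup is due to
Ambainis~\cite{Amb16}. Ye~\cite{Ye} gives the best current bound, which is nearly
quadratic, and an exact $O_\eps(1)$ versus $N^{1-\eps}$ separation under a promise.

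The closest work is that of Yamakawa and Zhandry~\cite{YZ}. We use their format of
a codeword whose symbols are fed to an oracle, and their method of proving
classical hardness from list recovery. Their predicate is the AND of all the oracle
answers, which has full degree. They reach success probability $1-o(1)$ on every
oracle by adding a $k$-wise independent shift to the solution. The variants
in~\cite{GGJL,RS} do the same and also retain an error.

Our quantum algorithm is an instance of Regev's reduction~\cite{Regev} in the form
of decoded quantum interferometry~\cite{DQI}. Jordan et al.\ apply a low-degree
polynomial to the number of satisfied constraints, and observe that only errors of
low weight then have to be decoded. This biases the output toward good solutions.
Kramer et al.~\cite{Kramer} derive from it a bounded-error query separation, under
the promise that the constraints are balanced. We use a polynomial that is Boolean
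and not symmetric. It vanishes on every invalid output, and the signs $\sigma_i$
remove the promise. Superpositions over sets of at most $\deg P$ blocks, with a
recursively composed outer function, are also the device behind the exact
composition algorithms of Chiruvella et al.~\cite{CKMPS}.

The sortedness function is from~\cite{Amb06}. O'Donnell et al.~\cite{OSTWZ} used
the fact that all certificates of its iterates have size at least $3^j$, and
Lemma~\ref{lem:bias} is a robust form of this fact. That random sets support
exactly uniform distributions was shown by Alon and Lovett~\cite{AL}. The
interpolation argument for list recovery is from~\cite{PV,GR,GUV}. We prove the
versions that we need.

In communication, Hidden Matching~\cite{BJK} is total, verifiable and exactly
solvable, but it is hard only for one-way classical protocols. The same holds for
the classical lower bounds on the verifiable problems of Anselm et
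al.~\cite{ADGG}, whose optimal two-way separation is for a problem without
efficient verification. The exponential separations for total Boolean
functions~\cite{Gav,LG} use bounded-error protocols. Our lower bound follows the
outline of~\cite{GGJL}, which tracks the first moment at which one player makes a
codeword likely. We replace their density-restoring partitions by a moment
estimate of the kind used in~\cite{IK,CGLQ}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the models. Section~\ref{sec:algorithm} gives the
exact algorithm for a general predicate. Section~\ref{sec:lower} chooses the
predicate and proves the classical query bound. Sections~\ref{sec:random}
and~\ref{sec:explicit} give the random and the explicit constructions.
Section~\ref{sec:comm} treats communication, and Section~\ref{sec:open} lists open
problems.

\section{Preliminaries}\label{sec:prelim}

Input bits take values in $\sgn$, and $[n]=\{1,\ldots,n\}$. For a tuple $a$ and a
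set $S$ of indices, $a_S$ is the restriction of $a$ to $S$.

\subsection{Search problems and query complexity}

A \emph{search problem} is a relation $\cS\subseteq\sgn^N\times\cC$, where $\cC$ is
finite. We call $c$ a \emph{solution} for $x$ if $(x,c)\in\cS$. The problem is
\emph{total} if every $x\in\sgn^N$ has a solution. Its verification cost $V(\cS)$ is
the maximum over $c$ of the decision-tree depth of the predicate ``$c$ is a solution
for $x$''.

We use the standard quantum query model~\cite{BBCMW}. A query maps $\ket i$ to
$x_i\ket i$ for $i\in[N]$ and fixes a dummy state $\ket0$. The equivalent bit query,
which maps $\ket{i,\sigma}$ to $\ket{i,\sigma x_i}$, is used in
Section~\ref{sec:explicit}. An algorithm is exact if, on every input, every output of
positive probability is a solution. The least number of queries of an exact algorithm
is $Q_E(\cS)$. The least number of queries of a randomized algorithm that finds a
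solution with probability at least $2/3$ on every input is $R(\cS)$. When the input is
uniformly random, a randomized algorithm can be made deterministic, without lowering
its success probability, by fixing its coins. The same applies to protocols.

\subsection{Fourier expansion}

A predicate $P:\sgn^n\to\{0,1\}$ has a unique expansion
\[
 P(z)=\sum_{S\subseteq[n]}\widehat P(S)\chi_S(z),\qquad \chi_S(z)=\prod_{i\in S}z_i .
\]
Its degree is the largest $|S|$ with $\widehat P(S)\ne0$. Since $P^2=P$, Parseval's
identity reads
\begin{equation}\label{eq:parseval}
 \sum_S\widehat P(S)^2=\E[P].
\end{equation}

\section{An exact quantum algorithm for low-degree predicates}\label{sec:algorithm}

A \emph{candidate} is a pair $c=(a,\sigma)$, where $a\in[N]^n$ has distinct entries
and $\sigma\in\sgn^n$. We call the $a_i$ its \emph{addresses}. On input $x$ the
candidate reads the word
\[
 z(c,x)=(\sigma_1x_{a_1},\ldots,\sigma_nx_{a_n}).
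\]
For a set $\cC$ of candidates and a predicate $P$, the problem $\Search(\cC,P)$ asks
for some $c\in\cC$ with $P(z(c,x))=1$.

\begin{definition}\label{def:balanced}
The set $\cC$ is \emph{$k$-balanced} if there are a probability distribution $\mu$ on
$\cC$ and a \emph{reference distribution} $\nu$ on $[N]^n$ with the following
property. For every $T\subseteq[n]$ with $|T|\le k$, the tuples $a_T$ and $\sigma_T$
are independent under $\mu$, the law of $a_T$ is the marginal $\nu_T$, and $\sigma_T$
is uniform.
\end{definition}

\begin{theorem}[Exact search]\label{thm:algorithm}
Let $P$ be a nonzero predicate of degree at most $d$, and let $\cC$ be $2d$-balanced.
Then $\Search(\cC,P)$ is total and has an exact quantum algorithm that makes $d$
parallel queries. The algorithm outputs each solution $c$ with probability
$\mu(c)/\E[P]$.
\end{theorem}

\subsection{The algorithm}

A \emph{label} is a pair $(S,u)$ with $S\subseteq[n]$, $|S|\le d$, $u\in[N]^S$ and
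$\nu_S(u)>0$. It names the monomial $x_u=\prod_{i\in S}x_{u_i}$. The algorithm prepares
a fixed superposition of labels and uses its queries to multiply each label by $x_u$.
It then applies a fixed isometry from labels to candidates and measures. The next
lemma supplies the isometry.

\subsection{Orthogonality of the monomials}

For each label define a vector in $\mathbb C^{\cC}$ by
\[
 \ket{\phi_{S,u}}=\frac1{\sqrt{\nu_S(u)}}
   \sum_{\substack{c=(a,\sigma)\in\cC\\ a_S=u}}\sqrt{\mu(c)}\,\chi_S(\sigma)\ket c .
\]

\begin{lemma}\label{lem:orthogonal}
If $\cC$ is $2d$-balanced, the vectors $\ket{\phi_{S,u}}$ are orthonormal.
\end{lemma}

\begin{proof}
The inner product of $\ket{\phi_{S,u}}$ and $\ket{\phi_{S',u'}}$ is
\[
 \frac{\E_\mu\bigl[\mathbf 1\{a_S=u,\ a_{S'}=u'\}\,\chi_{S\triangle S'}(\sigma)\bigr]}
      {\sqrt{\nu_S(u)\,\nu_{S'}(u')}} .
\]
The expectation involves only the coordinates in $T=S\cup S'$, and $|T|\le2d$. If
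$S\ne S'$, it vanishes because $\sigma_T$ is uniform and independent of $a_T$. If
$S=S'$, it equals $\nu_S(u)$ when $u=u'$ and zero otherwise.
\end{proof}

\subsection{From monomials to solutions}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
\step{The queries.}
Consider the state
\begin{equation}\label{eq:psi}
 \ket{\psi_x}=\frac1{\sqrt{\E[P]}}\sum_{(S,u)}\widehat P(S)\sqrt{\nu_S(u)}\;x_u\ket{S,u},
\end{equation}
where the sum is over labels. It is a unit vector by~\eqref{eq:parseval}. Without the
factors $x_u$ it does not depend on the input, so that state can be prepared for free.
To insert the factors, copy the entries of $u$ into $d$ query registers, padding with
the dummy index. Query all the registers and undo the copying.

\step{The isometry.}
By Lemma~\ref{lem:orthogonal}, the map $W:\ket{S,u}\mapsto\ket{\phi_{S,u}}$ is an
isometry, and it does not depend on $x$. For a given candidate $c=(a,\sigma)$ and a
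given $S$, only the label with $u=a_S$ contributes to the amplitude of $\ket c$. Hence
\begin{align*}
 W\ket{\psi_x}
 &=\frac1{\sqrt{\E[P]}}\sum_{c=(a,\sigma)}\sqrt{\mu(c)}
    \sum_{|S|\le d}\widehat P(S)\prod_{i\in S}\sigma_ix_{a_i}\,\ket c\\
 &=\frac1{\sqrt{\E[P]}}\sum_{c}\sqrt{\mu(c)}\,P(z(c,x))\ket c .
\end{align*}
The last step uses $\deg P\le d$. This is a unit vector supported on the solutions for
$x$. So a solution exists, and a measurement returns one with the stated
probabilities.
\end{proof}

\section{A predicate that is hard to force}\label{sec:lower}

We now fix the predicate used in the rest of the paper. Let
\[
 g(z_1,z_2,z_3,z_4)=\tfrac12(z_1z_3+z_2z_3+z_1z_4-z_2z_4).
\]
On $\sgn^4$ this equals $z_1z_3$ if $z_1=z_2$, and $z_1z_4$ otherwise. Up to the order
of the variables it is the sortedness function of~\cite{Amb06}. Let $g_0$ be a single
variable, and let $g_j$ be $g$ applied to four copies of $g_{j-1}$ on disjoint
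variables. Then $g_j$ is a $\sgn$-valued function of $4^j$ variables. It has mean zero,
degree $2^j$, and a decision tree of depth $3^j$.

For integers $j,m\ge1$ put
\begin{equation}\label{eq:params}
 n=2m\,4^j,\qquad d=2m\,2^j,\qquad t=\tfrac14m\,3^j,\qquad \rho=(2/3)^m .
\end{equation}
Divide $z\in\sgn^n$ into consecutive blocks $z^{(1)},\ldots,z^{(2m)}$ of length $4^j$,
and define
\begin{equation}\label{eq:predicate}
 P=P_AP_B,\qquad
 P_A(z)=\prod_{k=1}^m\frac{1+g_j(z^{(k)})}2,\qquad
 P_B(z)=\prod_{k=m+1}^{2m}\frac{1+g_j(z^{(k)})}2 .
\end{equation}
Each factor $P_A,P_B$ has mean $2^{-m}$, degree $d/2$, and a decision tree of depth
$m3^j$. Thus $\deg P=d$ and $V(\Search(\cC,P))\le2m3^j$. Note that $2d\le n$. Since
$(2/3)^7<1/16$, we also have
\begin{equation}\label{eq:rho}
 \rho\le N^{-4}\qquad\text{whenever }m\ge7\log_2N .
\end{equation}

The coordinates in $[n]$ are the leaves of a forest of $2m$ complete $4$-ary trees of
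depth $j$. Call a set $B$ of leaves \emph{branching} if every internal vertex whose
subtree meets $B$ has at least two children whose subtrees meet $B$. The empty set is
branching, and so is a union of branching sets. Hence every set $I$ of leaves has a
largest branching subset, whose size we denote by $w(I)$. The function $w$ is monotone,
it is additive over the trees, and $w(I)\le|I|$.

\begin{definition}\label{def:spread}
For $K\subseteq[N]$, a candidate $(a,\sigma)$ is \emph{$K$-heavy} if
$w(\{i:a_i\in K\})\ge t$. A set $\cC$ of candidates is \emph{$\ell$-spread}, where
$0\le\ell\le N$ is an integer, if for every $K$ with $|K|\le\ell$ at most $N$ members of
$\cC$ are $K$-heavy.
\end{definition}

\begin{theorem}[Classical lower bound]\label{thm:lower}
If $\cC$ is $\ell$-spread, then every randomized algorithm making at most $\ell$ queries
solves $\Search(\cC,P)$ on a uniformly random input with probability at most
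$(N+1)\rho$.
\end{theorem}

\subsection{The bias of a restriction}

\begin{lemma}\label{lem:bias}
Fix the variables of $g_j$ in a set $I$ to arbitrary values, and choose the others
independently and uniformly. Then $|\E[g_j]|\le w(I)/3^j$.
\end{lemma}

\begin{proof}
We first show that the multilinear polynomial $g$ satisfies
\begin{equation}\label{eq:gadget}
 |g(b)|\le\tfrac13\bigl(|b_1|+|b_2|+|b_3|+|b_4|\bigr)\qquad(b\in[-1,1]^4).
\end{equation}
Suppose that $b\in\{-1,0,1\}^4$. With at most one nonzero entry, $g(b)=0$. With two, at
most one monomial survives and $|g(b)|\le1/2$. With three or four, we use
$|g(b)|\le1$, which holds because $g(b)$ is an average of values of $g$ on $\sgn^4$.
For general $b$, let $Z_i$ equal the sign of $b_i$ with probability $|b_i|$ and zero
otherwise, independently. Then $g(b)=\E[g(Z)]$, and \eqref{eq:gadget} follows by
averaging.

Now use induction on $j$. For $j=0$ we have $w(I)=|I|$ and the claim is clear. For
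$j\ge1$, let $I_1,\ldots,I_4$ be the parts of $I$ in the four subtrees, and let $b_i$ be
the mean of the $i$th copy of $g_{j-1}$. By independence $\E[g_j]=g(b)$, and by induction
$|b_i|\le w(I_i)/3^{j-1}$. If at most one $w(I_i)$ is positive, then at most one $b_i$ is
nonzero and $g(b)=0$. Otherwise the union of the largest branching subsets of the $I_i$
is branching. Then $w(I)\ge\sum_iw(I_i)$, and \eqref{eq:gadget} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:light}
Suppose that $c$ is not $K$-heavy. Fix $x_K$ arbitrarily and choose the other bits of $x$
uniformly. Then each of $P_A$, $P_B$ and $P$ equals one at $z(c,x)$ with probability at
most $\rho$.
\end{lemma}

\begin{proof}
The coordinates of $z(c,x)$ in $I=\{i:a_i\in K\}$ are fixed. The others are independent
and uniform, because the addresses are distinct. Let $I^{(k)}$ be the part of $I$ in the
$k$th block. By Lemma~\ref{lem:bias} and $w(I)<t$,
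\[
 \Pr[P_A=1]\le\prod_{k=1}^m\frac{1+w(I^{(k)})/3^j}2
 \le2^{-m}e^{t/3^j}=\Bigl(\frac{e^{1/4}}2\Bigr)^m\le\rho .
\]
The same computation applies to $P_B$, and $P\le P_A$.
\end{proof}

\subsection{Adaptive queries}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that the algorithm is deterministic and queries exactly $\ell$ distinct
positions. Let $K_k$ be the set of the first $k$ of them. Write $H_{c,k}$ for the event
that $c$ is $K_k$-heavy but not $K_{k-1}$-heavy.

The position of the $k$th query is determined by the first $k-1$ answers. So these
answers determine whether $H_{c,k}$ occurs. Given them, the bits outside $K_{k-1}$ are
uniform, and Lemma~\ref{lem:light} gives
\[
 \Pr[H_{c,k}\text{ and $c$ is a solution}]\le\rho\Pr[H_{c,k}].
\]
No candidate is $K_0$-heavy, and heaviness is monotone. Therefore
$\sum_{c,k}\Pr[H_{c,k}]$ is the expected number of $K_\ell$-heavy candidates, which is at
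most $N$. It follows that some $K_\ell$-heavy candidate is a solution with probability at
most $N\rho$. If the output is not $K_\ell$-heavy, Lemma~\ref{lem:light} shows that it is
a solution with conditional probability at most $\rho$.
\end{proof}

\section{Nearly optimal query separations}\label{sec:random}

We need a set of candidates that is both balanced and spread. For use in
Section~\ref{sec:comm} we ask for one more property. A balanced set is \emph{split} if the
first $n/2$ addresses of every candidate lie in the first half of $[N]$, the remaining
addresses lie in the second half, and the two halves of the address tuple are independent
under the reference distribution $\nu$.

\begin{theorem}[A random set of candidates]\label{thm:random}
Let $N$ be even, $m=7\lceil\log_2N\rceil$ and $j\ge1$. Use the
parameters~\eqref{eq:params}, and suppose that $n\le N$. Then there is a split,
$2d$-balanced and $\ell$-spread set $\cC$ with $|\cC|\le N^{13d}$, where
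\[
 \ell=\Bigl\lfloor\tfrac1{28}\,N^{1-104(2/3)^j}\Bigr\rfloor .
\]
\end{theorem}

Let $\Omega$ be the set of all candidates whose first $n/2$ addresses lie in the first
half of $[N]$ and whose other addresses lie in the second half. Let $\nu$ be the law of the
address tuple of a uniform element of $\Omega$. Its two halves are independent. Draw
$M=N^{13d}$ independent uniform elements $\omega_1,\ldots,\omega_M$ of $\Omega$, and let
$\cC$ be the set of values obtained. Lemmas~\ref{lem:reweight} and~\ref{lem:spread} below
show that $\cC$ has both properties with probability at least $1/2$, which proves the
theorem.

\subsection{Making the marginals exact}

The sample is only approximately balanced. We correct it by changing the weights.

\begin{lemma}\label{lem:reweight}
With probability at least $3/4$, the set $\cC$ is $2d$-balanced with reference
distribution $\nu$.
\end{lemma}

\begin{proof}
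\step{A space of test functions.}
Let $\mathcal V$ be the span of the real functions on $\Omega$ that depend only on
$(a_T,\sigma_T)$ for some $T$ of size $2d$. Each pair $(a_i,\sigma_i)$ takes $N$ values, so
\[
 D:=\dim\mathcal V\le\binom n{2d}N^{2d}\le N^{4d}.
\]
Choose a basis $\varphi_1=1,\varphi_2,\ldots,\varphi_D$ that is orthonormal for the uniform
distribution on $\Omega$, and let $\varphi(\omega)\in\mathbb R^D$ be the vector of its
values. Then $\E[\varphi]=e_1$ and $\E[\varphi\varphi^{\mathsf T}]=I$.

The function $\|\varphi(\omega)\|^2$ does not depend on the choice of orthonormal basis.
Permutations of the two halves of $[N]$, together with changes of the signs $\sigma_i$, act
transitively on $\Omega$ and preserve $\mathcal V$. Hence this function is constant. Its
mean is $D$, so $\|\varphi(\omega)\|^2=D$ for every $\omega$.

\step{The correction.}
Put $\Gamma=M^{-1}\sum_k\varphi(\omega_k)\varphi(\omega_k)^{\mathsf T}$. The summands are
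independent, with mean $I$ and Frobenius norm $D$. Thus $\E\|\Gamma-I\|_F^2\le D^2/M$. By
Markov's inequality, the operator norm of $\Gamma-I$ is at most $1/(3\sqrt D)$ except with
probability $9D^3/M\le9N^{-d}\le1/4$. When this bound holds, $\Gamma$ is invertible and
$\|\Gamma^{-1}-I\|\le1/(2\sqrt D)$. Give $\omega_k$ the weight
\[
 \mu_k=\frac1M\,\varphi(\omega_k)^{\mathsf T}\Gamma^{-1}e_1
      =\frac1M\Bigl(1+\varphi(\omega_k)^{\mathsf T}(\Gamma^{-1}-I)e_1\Bigr)\ge\frac1{2M}.
\]
Then
\[
 \sum_k\mu_k\varphi(\omega_k)=\Gamma\Gamma^{-1}e_1=\E[\varphi].
\]
After repeated samples are merged, the weights therefore form a probability distribution on
$\cC$ that gives every function in $\mathcal V$ its uniform mean. Applying this to the
indicator of each value of $(a_T,\sigma_T)$ gives Definition~\ref{def:balanced}.
\end{proof}

\subsection{Counting heavy candidates}

\begin{lemma}\label{lem:spread}
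With probability at least $3/4$, the set $\cC$ is $\ell$-spread.
\end{lemma}

\begin{proof}
\step{Branching sets.}
Let $\Phi_k$ be the sum of $7^{-|B|}$ over the nonempty branching sets $B$ in one tree of
depth $k$. Such a set consists of nonempty branching sets in two, three or four of the
subtrees. Hence
\[
 \Phi_0=\tfrac17,\qquad \Phi_{k+1}=6\Phi_k^2+4\Phi_k^3+\Phi_k^4 .
\]
Since $6/7^2+4/7^3+1/7^4=323/2401<1/7$, induction gives $\Phi_k\le1/7$ for all $k$. Summing
over all branching sets of the forest, and using $2m\le8t/3$, we obtain
\[
 \sum_B7^{-|B|}\le(8/7)^{2m}\le2^t .
\]

\step{One set of positions.}
Fix $K$ with $|K|\le\ell$ and put $\delta=2\ell/N$. By the choice of $\ell$ and the identity
$d/t=8(2/3)^j$,
\[
 14\delta\le N^{-104(2/3)^j}=N^{-13d/t}.
\]
In each half, the addresses of a uniform element of $\Omega$ are drawn without replacement.
So all the addresses indexed by a given set $B$ fall in $K$ with probability at most
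$\delta^{|B|}$. The element is $K$-heavy only if this happens for some branching $B$ with
$|B|\ge t$. As $7\delta\le1$, the probability of that is at most
\[
 \sum_{|B|\ge t}\delta^{|B|}\le(7\delta)^t\sum_B7^{-|B|}\le(14\delta)^t\le\frac1M .
\]

\step{All sets of positions.}
At least $N$ of the samples are $K$-heavy with probability at most
$\binom MNM^{-N}\le1/N!$. There are at most $2^N$ sets $K$, and $2^N/N!\le1/4$ because
$N\ge n\ge8$.
\end{proof}

\subsection{Choosing the depth}

\begin{corollary}\label{cor:query}
Theorems~\ref{thm:intro-log} and~\ref{thm:intro-linear} hold.
\end{corollary}

\begin{proof}
Let $\cS=\Search(\cC,P)$, with $\cC$ from Theorem~\ref{thm:random}. By
Theorem~\ref{thm:algorithm} it is total, and
\[
 Q_E(\cS)\le d=O(2^j\log N),\qquad V(\cS)=O(3^j\log N).
\]
By Theorem~\ref{thm:lower} and~\eqref{eq:rho}, an algorithm with $\ell$ classical queries
succeeds with probability at most $(N+1)N^{-4}\le1/N$.

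For Theorem~\ref{thm:intro-log}, take a constant $j\ge1$ with $104(2/3)^j\le\eps/2$. Then
$\ell\ge\lfloor N^{1-\eps/2}/28\rfloor\ge N^{1-\eps}$ for large $N$.

For Theorem~\ref{thm:intro-linear}, take $j=\lceil\log_{3/2}(104\log_2N)\rceil$. Then
$N^{104(2/3)^j}\le2$, so $\ell\ge\lfloor N/56\rfloor$. Since $\log_{3/2}2<1.71$, we have
$2^j=O(\log^{1.71}N)$ and $3^j=O(\log^{2.71}N)$. In both cases $n\le N$ for large $N$.
\end{proof}

\subsection{Logarithmically many queries are necessary}

\begin{proposition}\label{prop:log-needed}
Let $\cS$ be a total search problem and $T=Q_E(\cS)$. There is a deterministic algorithm
that makes at most $2^{T+1}V(\cS)$ queries and solves $\cS$ with probability at least $2/3$
on a uniformly random input.
\end{proposition}

\begin{proof}
Each final amplitude of the exact algorithm is a polynomial of degree at most $T$ in the
input~\cite{BBCMW}. A nonzero multilinear polynomial of degree at most $T$ is nonzero on at
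least a $2^{-T}$ fraction of the cube~\cite{NS}.

The classical algorithm works in rounds. Before each round, the input is uniform on the
subcube consistent with the answers so far. Choose a basis state whose final amplitude is not
identically zero on this subcube, and let $c$ be the output it produces. By exactness, $c$ is
a solution wherever this amplitude is nonzero, which has conditional probability at least
$2^{-T}$. Check $c$ with $V(\cS)$ queries, and stop if it is a solution. All $2^{T+1}$ rounds
fail with probability at most $e^{-2}<1/3$.
\end{proof}

\section{An exact polynomial-time algorithm}\label{sec:explicit}

The isometry of Section~\ref{sec:algorithm} need not have a small circuit. We now take the
candidates from a folded Reed--Solomon code, for which it reduces to unique decoding.

\begin{theorem}[An explicit set of candidates]\label{thm:explicit}
Fix $0<\alpha<\frac12\log_2\frac32$. For every sufficiently large power of two $s$ there are
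parameters $j,m$, a length $N\ge2^s$, and a set $\cC$ with the following properties.
\begin{enumerate}
\item We have $m\ge7\log_2N$, and $n$ and $\log N$ are at most $s^{O(1)}$.
\item The set $\cC$ is split, $2d$-balanced and $\ell$-spread, with $\ell\ge N^\alpha$.
\item Members of $\cC$ have descriptions of length $s^{O(1)}$, from which solutions of
$\Search(\cC,P)$ can be checked in time $s^{O(1)}$.
\item A uniform circuit of $s^{O(1)}$ Hadamard, Toffoli, NOT and query gates outputs a solution
with probability one on every input.
\end{enumerate}
\end{theorem}

Together with Theorem~\ref{thm:lower} and~\eqref{eq:rho}, this gives
Theorem~\ref{thm:intro-explicit}.

\subsection{The construction}

Choose a positive integer $A$ with
\begin{equation}\label{eq:A}
 \alpha':=\frac{A\log_2(3/2)-2}{2A+3}>\alpha,
\end{equation}
and set
\[
 j=A\log_2s,\qquad q=4^js^3=s^{2A+3},\qquad r=\log_2q,\qquad m=8rs .
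\]
Define $n,d,t$ by~\eqref{eq:params}, and put $\kappa=2ds$. For large $s$ we have $16r<s$, and so
\[
 \kappa\le ns=16rs^2\,4^j<q .
\]
Fix a basis of $\F_q$ over $\F_2$ and a generator $\gamma$ of $\F_q^\times$. Since $q=s^{O(1)}$,
exhaustive search constructs the field and $\gamma$ in polynomial time.

For $i\in[n]$ let $\xi_i=\gamma^{(i-1)s}$. A polynomial $f\in\F_q[X]$ of degree less than
$\kappa$ has the $n$ \emph{symbols}
\[
 y_i(f)=\bigl(f(\xi_i),f(\gamma\xi_i),\ldots,f(\gamma^{s-1}\xi_i)\bigr)\in\F_q^s .
\]
The $ns$ evaluation points are distinct and nonzero. The input consists of $n$ consecutive tables
of $q^s/2$ bits each, so $N=nq^s/2$. Write a symbol as $rs$ bits. The first $rs-1$ bits of
$y_i(f)$ specify an address $a_i$ in the $i$th table, and the last bit specifies the sign
$\sigma_i$. Let $\cC$ be the set of candidates obtained in this way. Distinct polynomials give
distinct candidates, and we describe a candidate by the coefficients of $f$.

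We have $q^s\le N\le q^{s+1}$, so $m=8rs\ge7\log_2N$ once $s\ge7$. This proves items~1 and~3. For a
uniformly random $f$, any $\kappa$ evaluations are independent and uniform, and hence so are any
$2d$ symbols. Thus $\cC$ is $2d$-balanced and split, with the reference distribution that picks one
address from each table independently and uniformly.

\subsection{List recovery}

Put
\[
 h=\Bigl\lfloor\frac{(3/2)^j}{16s^2}\Bigr\rfloor,\qquad
 \ell=\Bigl\lfloor\frac{h^s-1}2\Bigr\rfloor .
\]
Then $h\le q$ and $sh\kappa=4m2^js^2h\le t$. As $s\to\infty$, both $\log h/\log q$ and
$\log\ell/\log N$ tend to $\alpha'$. So $\ell\ge N^\alpha$ for large $s$, and the next lemma
completes item~2.

\begin{lemma}\label{lem:list}
The set $\cC$ is $\ell$-spread.
\end{lemma}

\begin{proof}
Let $|K|\le\ell$. Each address in $K$ is specified by two symbols, one for each sign. Let
$Y\subseteq\F_q^s$ be the set of all these symbols. Since $|Y|\le2\ell<h^s$, some nonzero polynomial
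$U(Y_0,\ldots,Y_{s-1})$ over $\F_q$, of degree less than $h$ in each variable, vanishes on $Y$.

Suppose that the candidate of $f$ is $K$-heavy. Since $w(I)\le|I|$, at least $t$ of its symbols lie
in $Y$. The polynomial
\[
 U_f(X)=U\bigl(f(X),f(\gamma X),\ldots,f(\gamma^{s-1}X)\bigr)
\]
then vanishes at $t$ or more of the points $\xi_i$. Its degree is less than $sh\kappa\le t$, so
$U_f=0$.

Let $\zeta$ satisfy $\zeta^{q-1}=\gamma$ in an algebraic closure of $\F_q$. Then
$\zeta^{q^k}=\gamma^k\zeta$ for all $k\ge0$. Thus $\zeta$ has $q-1$ distinct conjugates, and its
degree over $\F_q$ is $q-1$. As $\deg f<q-1$, the value $f(\zeta)$ determines $f$. Moreover
$f(\gamma^k\zeta)=f(\zeta)^{q^k}$. The equation $U_f(\zeta)=0$ therefore says that $f(\zeta)$ is a
root of
\[
 U\bigl(Z,Z^q,\ldots,Z^{q^{s-1}}\bigr).
\]
Because $h\le q$, distinct monomials of $U$ give distinct powers of $Z$. So this polynomial is nonzero
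and has degree less than $q^s$. There are fewer than $q^s\le N$ possibilities for $f$.
\end{proof}

\subsection{The circuit}

Any deterministic polynomial-time computation can be performed reversibly, with clean workspace, by
Toffoli and NOT gates. We also use unique decoding of Reed--Solomon codes in the following
form~\cite{Massey}. Let $(\eta_\xi)$ be a vector over $\F_q$, indexed by distinct nonzero field
elements, with at most $\kappa/2$ nonzero entries. Then it can be recovered in deterministic
polynomial time from the power sums
\begin{equation}\label{eq:syndrome}
 \sum_\xi\eta_\xi\,\xi^k\qquad(0\le k<\kappa).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Only item~4 remains. An arbitrary string $y\in\F_2^{nrs}$ consists of $n$ symbols, and so it specifies
addresses $a_i$ and signs $\sigma_i$. Define
\[
 F(y)=P(\sigma_1x_{a_1},\ldots,\sigma_nx_{a_n}).
\]
The map from the coefficient bits of $f$ to the bits of its symbols is linear over $\F_2$. Let $G$ be
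its matrix. The solutions are the polynomials with $F(Gf)=1$.

\step{Preparing the accepting strings.}
Negating $z_1$ and $z_2$ negates $g$. By induction there is an efficiently computable set $J$ of
variables, containing the first one, whose negation negates $g_j$ at every input. Start from the uniform
superposition over the inputs of $g_j$ whose first variable is $1$. Record in an ancilla whether
$g_j=-1$, and if so negate the variables in $J$. The first variable now reveals the ancilla, so we can
erase it. This gives the uniform superposition over $g_j^{-1}(1)$. Doing so in every block gives the
uniform superposition over $z\in P^{-1}(1)$.

For each $i$, adjoin a uniform superposition over the addresses $a_i$ of the $i$th table, and use one bit
query to replace $z_i$ by $\sigma_i=z_ix_{a_i}$. The state is now proportional to $\sum_yF(y)\ket y$.

\step{The Fourier transform.}
Apply a Hadamard gate to each bit of $y$. The state becomes proportional to
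$\sum_\eta\widehat F(\eta)\ket\eta$, where $F(y)=\sum_\eta\widehat F(\eta)(-1)^{\eta\cdot y}$. Since
$\deg P=d$, the function $F$ is a sum of functions of at most $d$ symbols each. Thus, for every input $x$,
each $\eta$ with $\widehat F(\eta)\ne0$ is nonzero in at most $d$ symbols.

\step{Exact decoding.}
For each evaluation point $\xi$, read the corresponding $r$ bits of $\eta$ as an element
$\eta_\xi\in\F_q$, using the basis dual to ours under the trace form. If $f=\sum_kf_kX^k$, then
\[
 \eta\cdot Gf=\sum_\xi\Tr\bigl(\eta_\xi f(\xi)\bigr)
 =\sum_{k<\kappa}\Tr\Bigl(f_k\sum_\xi\eta_\xi\xi^k\Bigr).
\]
Hence $G^{\mathsf T}\eta$ lists the power sums~\eqref{eq:syndrome} in the dual basis. At most
$ds=\kappa/2$ of the $\eta_\xi$ are nonzero, so the decoder recovers $\eta$ from $G^{\mathsf T}\eta$ on the
entire support of the state. Compute $G^{\mathsf T}\eta$ into a new register, and add the decoder's output
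to the register holding $\eta$ to erase it. This leaves a state proportional to
$\sum_\eta\widehat F(\eta)\ket{G^{\mathsf T}\eta}$.

A final layer of Hadamard gates produces a state proportional to
\[
 \sum_f\sum_\eta\widehat F(\eta)(-1)^{\eta\cdot Gf}\ket f=\sum_fF(Gf)\ket f .
\]
Every outcome of a measurement of this state is a solution.
\end{proof}

\subsection{Random oracles}

\begin{corollary}\label{cor:oracle}
There is an oracle search problem with the following properties. For every oracle it is total, its solutions
can be verified in deterministic polynomial time, and a uniform polynomial-size quantum circuit solves it with
probability one. With probability one over a random oracle, no probabilistic polynomial-time machine solves it
with success probability $2/3$ on all inputs.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:explicit} with $\alpha=1/4$. For each large power of two $s$, read an instance of length
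$N=N_s$ from its own set of oracle strings, of length $s^{O(1)}$. On input $1^s$ the task is to solve this
instance. On other inputs every answer is accepted. The first group of claims follows from the theorem.

Fix a probabilistic polynomial-time machine. For large $s$ it makes at most $N_s^{1/4}$ queries. The rest of the
oracle is independent of the instance and can be treated as part of the machine's coins. By
Theorem~\ref{thm:lower}, its success probability on $1^s$, averaged over the oracle, is at most $1/N_s$. So it
reaches success probability $2/3$ for a set of oracles of measure at most $3/(2N_s)$, which tends to zero. The
machine therefore solves the problem only for a null set of oracles, and there are countably many machines.
\end{proof}

\section{Applications to communication}\label{sec:comm}

Let $\cC$ be split. Give the first half $x_A$ of the input to Alice and the second half $x_B$ to Bob. The value
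$P_A(z(c,x))$ depends only on $x_A$, and we say that $x_A$ \emph{accepts} $c$ if it is one. Acceptance by $x_B$ is
defined with $P_B$. A candidate is a solution exactly when both halves accept it, which each player can check by
reading $m3^j$ of their own bits.

In a quantum simultaneous-message protocol, each player sends one state to a referee, who has no input and announces
a candidate. A classical protocol is a binary tree whose internal nodes are owned by the players and whose leaves are
labelled by candidates. A randomized protocol is a distribution over such trees. If only one player has to know the
output, the lower bound below decreases by at most $\lceil\log_2|\cC|\rceil$, which is polylogarithmic in all our
examples.

\begin{theorem}[Two-party search]\label{thm:comm}
Let $\cC$ be split, $2d$-balanced and $\ell$-spread, with $N\ge40$ and $m\ge7\log_2N$. Then $\Search(\cC,P)$ has an
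exact quantum simultaneous-message protocol of cost $d\lceil\log_2(nN+1)\rceil$, without shared randomness or
entanglement. Every randomized protocol that communicates at most
\[
 \frac\ell{m3^j}-\log_2N-2
\]
bits succeeds with probability at most $1/N$ on a uniformly random input.
\end{theorem}

\subsection{What a large set of inputs can favor}

Put $p=\lfloor\ell/(m3^j)\rfloor$ and $\theta=4\rho$. For a nonempty set $X$ of inputs of one player, let $\pi_X(c)$ be
the fraction of $X$ that accepts $c$. The \emph{density} of $X$ is $|X|/2^{N/2}$.

\begin{lemma}\label{lem:moment}
If $p\ge1$ and $X$ has density at least $2^{-p}$, then
\[
 \sum_{c\,:\,\pi_X(c)\ge\theta}\pi_X(c)\le4N .
\]
\end{lemma}

\begin{proof}
Let $\cD=\{c\in\cC:\pi_X(c)\ge\theta\}$. For a uniformly random input of the player, let $Z$ be the number of members of
$\cD$ that it accepts.

Let $1\le k\le p$ and $c_1,\ldots,c_{k-1}\in\cD$. The event that all these candidates are accepted is decided by a
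decision tree of depth at most $(k-1)m3^j\le\ell$. Condition on a leaf of this tree, and let $K$ be the set of positions
queried. At most $N$ candidates are $K$-heavy. By Lemma~\ref{lem:light}, each of the others is accepted with conditional
probability at most $\rho$. The conditional expectation of $Z$ is therefore at most $N+\rho|\cD|$. Summing over
$c_1,\ldots,c_{k-1}$ gives
\[
 \E[Z^k]\le(N+\rho|\cD|)\,\E[Z^{k-1}],
\]
and hence $\E[Z^p]\le(N+\rho|\cD|)^p$. By Jensen's inequality and the density of $X$,
\[
 \sum_{c\in\cD}\pi_X(c)=\E[Z\mid X]\le\bigl(2^p\,\E[Z^p]\bigr)^{1/p}\le2N+2\rho|\cD| .
\]
Each term on the left is at least $4\rho$. So $2\rho|\cD|$ is at most half of the left side, and the claim follows.
\end{proof}

\subsection{The two bounds}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
\step{The quantum protocol.}
Write a label $(S,u)$ as a pair of labels $(S_A,u_A)$ and $(S_B,u_B)$, one for each half of $[n]$. We have
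$\widehat P(S)=\widehat{P_A}(S_A)\widehat{P_B}(S_B)$. The probability $\nu_S(u)$ factors in the same way because $\cC$ is
split, and so does $x_u$. Hence the state~\eqref{eq:psi} is a tensor product of a state depending only on $x_A$ and a state
depending only on $x_B$. Each is supported on lists of at most $d/2$ pairs $(i,u_i)$, so it fits in
$(d/2)\lceil\log_2(nN+1)\rceil$ qubits. The players send these states, and the referee applies $W$ and measures.

\step{Exposed candidates.}
Consider a deterministic protocol of depth $b\le\ell/(m3^j)-\log_2N-2$. Then $b\le N$ and $p\ge b+\log_2(2N)$. The inputs
that reach a node $v$ form a rectangle $X_v\times Y_v$, and we discard nodes that no input reaches. Given that $v$ is
reached, the two inputs are independent and uniform on $X_v$ and $Y_v$. So $c$ is a solution with conditional probability
$\pi_{X_v}(c)\pi_{Y_v}(c)$.

Call $v$ \emph{large} if both $X_v$ and $Y_v$ have density at least $2^{-p}$. Ancestors of large nodes are large. Call $c$
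\emph{exposed} at $v$ if $\pi_{X_v}(c)\ge\theta$ or $\pi_{Y_v}(c)\ge\theta$. At the root both fractions equal
$2^{-m}<\theta$, so nothing is exposed there.

Let $v$ be a large node other than the root, and let $\cD_v$ be the set of candidates exposed at $v$ but not at its parent.
Suppose that Alice owns the parent, the other case being symmetric. Bob's set is then the same at both nodes. Thus every
$c\in\cD_v$ has $\pi_{Y_v}(c)<\theta$, and therefore $\pi_{X_v}(c)\ge\theta$. By Lemma~\ref{lem:moment},
\begin{equation}\label{eq:exposed}
 \Pr[\text{some $c\in\cD_v$ is a solution}\mid v\text{ is reached}]
 \le\sum_{c\in\cD_v}\pi_{X_v}(c)\pi_{Y_v}(c)\le4N\theta .
\end{equation}

\step{The success probability.}
A successful run is of one of three kinds.
\begin{enumerate}
\item It ends at a leaf that is not large. There are at most $2^b$ leaves, so this has probability at most
$2^{b-p}\le1/(2N)$.
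\item It ends at a leaf whose label is not exposed there. Such a label is a solution with conditional probability at most
$\theta$.
\item It ends at a large leaf whose label is exposed there. Then the label lies in $\cD_v$ for some large node $v$ on the
path. The probabilities of reaching the nodes other than the root sum to at most $b$. By~\eqref{eq:exposed}, these runs have
probability at most $4Nb\theta$.
\end{enumerate}
By~\eqref{eq:rho}, $\theta\le4N^{-4}$. The total is at most
\[
 \frac1{2N}+\theta(1+4Nb)\le\frac1{2N}+\frac{20}{N^2}\le\frac1N .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:comm}
Theorem~\ref{thm:intro-comm} holds. Moreover, for every $0<\alpha<\frac12\log_2\frac32$, the explicit sets of
Section~\ref{sec:explicit} give a separation of $\polylog N$ from $N^\alpha$ between the same two models.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:comm} to the two sets in the proof of Corollary~\ref{cor:query}. For constant $j$, the quantum cost is
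$O_\eps(\log^2N)$ and the classical bound is $\Omega_\eps(N^{1-\eps/2}/\log N)$, which exceeds $N^{1-\eps}$ for large $N$. For
the second choice of $j$, both $d\log N$ and $m3^j$ are $O(\log^{3.71}N)$, and $\ell=\Omega(N)$. For the last claim, use
Theorem~\ref{thm:explicit} with a slightly larger $\alpha$ to absorb the factor $m3^j=\polylog N$.
\end{proof}

\section{Conclusion and open problems}\label{sec:open}

The polynomial relation~\eqref{eq:cubic} does not extend from total functions to total search problems with verifiable
solutions. The reason is a polynomial gap for one Boolean function. Its degree, which sets the quantum cost, is smaller than the
number of inputs needed to bias it, which sets the classical cost. A code turns this gap into an exponential one. Three
quantitative questions remain.

\paragraph{Both endpoints at once.}
Theorem~\ref{thm:intro-log} is optimal on the quantum side and Theorem~\ref{thm:intro-linear} on the classical side. In our
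construction the depth $j$ trades one for the other.

\begin{problem}
Is there a total search problem with $V(\cS)=\polylog N$, $Q_E(\cS)=O(\log N)$ and $R(\cS)=\Omega(N)$?
\end{problem}

\paragraph{The explicit exponent.}
The limit $\frac12\log_2\frac32$ comes from the two demands on the Reed--Solomon code. Its field must have more than $4^j$
elements, while interpolation allows individual degree only about $(3/2)^j$.

\begin{problem}
Can an exact algorithm running in time $\polylog N$ achieve a classical lower bound of $N^{1-\eps}$ for a total, efficiently
verifiable problem?
\end{problem}

\paragraph{Communication.}
Lemma~\ref{lem:moment} charges $m3^j$ queries for each bit of communication, and our quantum messages contain $d$ addresses.

\begin{problem}
Can the logarithmic factor in the classical bound of Theorem~\ref{thm:intro-comm} be removed? Can $O(\log N)$ qubits give an exact
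protocol for a total, verifiable problem of randomized two-way complexity $N^{\Omega(1)}$?
\end{problem}

{\small
\begin{thebibliography}{99}

\bibitem{AL} N.~Alon and S.~Lovett. Almost $k$-wise vs.\ $k$-wise independent permutations, and uniformity for general group
actions. \emph{Theory of Computing} 9, 2013.

\bibitem{Amb06} A.~Ambainis. Polynomial degree vs.\ quantum query complexity. \emph{J.\ Comput.\ Syst.\ Sci.} 72(2), 2006.

\bibitem{Amb16} A.~Ambainis. Superlinear advantage for exact quantum algorithms. \emph{SIAM J.\ Comput.} 45(2), 2016.

\bibitem{ADGG} R.~Anselm, M.~Ding, D.~Gilboa, and S.~Grewal. Optimal and verifiable quantum advantages in communication
complexity. arXiv:2610.05585, 2026.

\bibitem{BJK} Z.~Bar-Yossef, T.~S. Jayram, and I.~Kerenidis. Exponential separation of quantum and classical one-way
communication complexity. \emph{SIAM J.\ Comput.} 38(1), 2008.

\bibitem{BBCMW} R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca, and R.~de~Wolf. Quantum lower bounds by polynomials.
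\emph{J.\ ACM} 48(4), 2001.

\bibitem{BH} G.~Brassard and P.~H{\o}yer. An exact quantum polynomial-time algorithm for Simon's problem. In \emph{ISTCS}, 1997.

\bibitem{CKMPS} G.~Chiruvella, C.~Kayal, R.~Mittal, M.~Paraashar, and N.~Saurabh. Exact quantum algorithms for composed Boolean
functions. arXiv:2611.16412, 2026.

\bibitem{CGLQ} K.-M. Chung, S.~Guo, Q.~Liu, and L.~Qian. Tight quantum time-space tradeoffs for function inversion. In
\emph{FOCS}, 2020.

\bibitem{Gav} D.~Gavinsky. On the quantum communication complexity of total functions. arXiv:2608.18784, 2026.

\bibitem{GGJL} M.~G\"o\"os, T.~Gur, S.~Jain, and J.~Li. Quantum communication advantage in TFNP. In \emph{STOC}, 2025.
arXiv:2411.03296.

\bibitem{GR} V.~Guruswami and A.~Rudra. Explicit codes achieving list decoding capacity: error-correction with optimal redundancy.
\emph{IEEE Trans.\ Inf.\ Theory} 54(1), 2008.

\bibitem{GUV} V.~Guruswami, C.~Umans, and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes.
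\emph{J.\ ACM} 56(4), 2009.

\bibitem{IK} R.~Impagliazzo and V.~Kabanets. Constructive proofs of concentration bounds. In \emph{APPROX--RANDOM}, 2010.

\bibitem{DQI} S.~P. Jordan, N.~Shutty, M.~Wootters, A.~Zalcman, A.~Schmidhuber, R.~King, S.~V. Isakov, T.~Khattar, and R.~Babbush.
Optimization by decoded quantum interferometry. \emph{Nature}, 2025. arXiv:2408.08292.

\bibitem{Kramer} M.~J. Kramer, E.~Gil-Fuster, B.~D.~M. Jones, J.~Eisert, and F.~J. Schreiber. A provable quantum advantage for
approximate optimization via decoded quantum interferometry. arXiv:2610.02145, 2026.

\bibitem{LG} F.~Le~Gall. Improved separations between quantum and classical communication complexity of total functions.
arXiv:2609.16726, 2026.

\bibitem{Massey} J.~L. Massey. Shift-register synthesis and BCH decoding. \emph{IEEE Trans.\ Inf.\ Theory} 15(1), 1969.

\bibitem{Mid} G.~Midrijanis. Exact quantum query complexity for total Boolean functions. arXiv:quant-ph/0403168, 2004.

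\bibitem{NS} N.~Nisan and M.~Szegedy. On the degree of Boolean functions as real polynomials. \emph{Computational Complexity} 4,
1994.

\bibitem{OSTWZ} R.~O'Donnell, X.~Sun, L.-Y. Tan, J.~Wright, and Y.~Zhao. A composition theorem for parity kill number. In
\emph{CCC}, 2014. arXiv:1312.2143.

\bibitem{PV} F.~Parvaresh and A.~Vardy. Correcting errors beyond the Guruswami--Sudan radius in polynomial time. In \emph{FOCS},
2005.

\bibitem{RS} S.~Ragavan and N.~Shutty. Quantum algorithms for OPI variants beyond locality and classical decodability.
arXiv:2610.00502, 2026.

\bibitem{Regev} O.~Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J.\ ACM} 56(6), 2009.

\bibitem{YZ} T.~Yamakawa and M.~Zhandry. Verifiable quantum advantage without structure. \emph{J.\ ACM} 71(3), 2024.
arXiv:2204.02063.

\bibitem{Ye} Z.~Ye. Separations between randomized and exact quantum query complexity for Boolean functions. arXiv:2611.21189,
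2026.

\end{thebibliography}
}
\end{document}
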